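\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jet}{Jet}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{theor}[equation]{Theorem}
\newtheorem{coro}[equation]{Corollary}
\numberwithin{equation}{section}

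\begin{document}
\title{Elements of infinite height in loop space homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In~\cite{hu}, Hu carried string topology over from manifolds to finite complexes $X$, and showed that it is governed by Koszul duality between the cochains on $X$ and the chains on its loop spaces. For single loops, a simply connected $X$ and a field $\F$, the homology of the Koszul dual is the Pontryagin ring
\begin{equation}
H=H_*(\Omega X;\F)\cong \Ext_{C^*X}(\F,\F).
\end{equation}
Polynomial subalgebras of this ring are a basic source of multiplicative information. For example, Jones and McCleary~\cite{jm} lift central ones to the Chas--Sullivan algebra, and deduce the existence of closed geodesics.

In characteristic $0$, the ring $H$ is the enveloping algebra of a graded Lie algebra~\cite{mm}, so every non-zero even element of that Lie algebra generates a polynomial ring. For $\F=\F_p$, there are two classical cases. Halperin~\cite{hal}, building on Anick~\cite{anick}, showed that $H$ is again an enveloping algebra if $p$ is odd and $X$ is $r$-connected of dimension at most $rp$. F\'elix, Halperin and Thomas~\cite{fht} showed that if $H$ has polynomial growth, then it is a finite module over a central polynomial ring.

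For an arbitrary finite complex at an arbitrary prime, one knows that $H$ has finite depth~\cite{fhlt}, and there are recent results on growth, such as those of Duan and Xie~\cite{dx}. To my knowledge, it was not known whether $H$ can be \emph{nil}, that is, whether all its homogeneous elements of positive degree can be nilpotent. This is the Burnside problem for loop space homology. Finiteness conditions on an abstract algebra do not settle such a question: infinite-dimensional nil algebras can be finitely generated~\cite{golod}, and a finitely presented one has recently been announced~\cite{oai}.
\vspace{4mm}

In this paper, we solve the problem for all simply connected finite complexes and all primes.

\begin{theor}\label{main}
Let $X$ be a simply connected finite CW-complex and $p$ a prime with $\widetilde H_*(X;\F_p)\neq 0$. Then $H_*(\Omega X;\F_p)$ contains a primitive element $x$ of positive degree such that $x^n\neq 0$ for all $n$.
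\end{theor}

Finiteness cannot be dropped, as $\mathbb{C}P^\infty$ and $K(\mathbb{Z},3)$ show.

\begin{coro}
For $X$ and $p$ as above, $H_*(\Omega X;\F_p)$ is a free module over a polynomial Hopf subalgebra $\F_p[x]$. In particular, the mod $p$ Betti numbers of $\Omega X$ satisfy $b_n\leq b_{n+|x|}$ for all $n$.
\end{coro}

\begin{proof}
A connected Hopf algebra is free over any Hopf subalgebra~\cite{mm}.
\end{proof}

From now on, $\F=\F_p$ is the coefficient field, $X$ is a simply connected finite complex of dimension at most $d$, where $d\geq2$, and $K=H^*(\Omega X)$. \emph{When $p=2$, all degrees count as even and none as odd.} Let $K(m)$ be the quotient Hopf algebra of $K$ by the ideal generated by the odd classes and the classes of positive degree less than $m$. Let $H(m)\subseteq H$ be the dual Hopf subalgebra.

In the range of Anick and Halperin, all $p$-th powers of positive degree in $K$ vanish~\cite{anick}. A weak form of this property already gives a much stronger conclusion than Theorem~\ref{main}.

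\begin{theor}\label{domain}
Suppose that the $p$-th powers in $H^*(\Omega X;\F_p)$ span a finite-dimensional subspace. Then for $m$ large, $H(m)$ has no zero divisors. In particular, every non-zero primitive of sufficiently large even degree has infinite height. If $p=2$, then $H$ is a finite free module over a normal Hopf subalgebra without zero divisors.
\end{theor}

The method is to construct characters, i.e.\ homomorphisms from Hopf subalgebras of $H$ to commutative domains. Dually, we construct grouplike power series with coefficients in quotients of $K$. We think of $C^*\Omega X$ as the functions on the group $\Omega X$, which form a local system on $X$ under right translation.

In Section~\ref{jetsec}, we show that every class of large degree in $K$ is, up to decomposables, translation invariant to any prescribed order at the identity. In Section~\ref{expsec}, we show that such an almost invariant function has, after a Frobenius twist, an exponential. In Section~\ref{charsec}, a descent argument makes one of these exponentials grouplike, and we deduce the two theorems.

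The exponential is a homotopy coherent form of the classical identity $\gamma_p(ab)=a^p\gamma_p(b)$: products of elements with vanishing $p$-th powers have canonical divided powers. It is also related to Hu's observation~\cite[Section 3]{hu} that the cochains on an iterated suspension form a trivial algebra. A cubical filtration of local systems on $X$, played against the dimension of $X$, is used for a different purpose in~\cite{dx}.
\vspace{2mm}

\noindent\textbf{Remark:} The same question can be asked about the higher Koszul duals $H_*(\Omega^kX;\F_p)$ of~\cite{hu}. We do not answer it for $k\geq 2$.

\section{The Infinitesimal Story}\label{jetsec}

We work with $\infty$-categories~\cite{ha}, so all limits, colimits and tensor products are derived. Let $G$ be a topological group modelling $\Omega X$, with multiplication $\mu$. A \emph{local system} on $X$ is a spectrum or an $\F$-complex $M$ with an action of $G$. We write $\Gamma(X;M)$ for its sections, $H^n(X;M)=\pi_{-n}\Gamma(X;M)$, and $\Gamma(X,*;M)$ for the fiber of the restriction $\Gamma(X;M)\to M$ to the base point. The skeletal filtration of $X$ gives two facts.
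\begin{enumerate}
\item[(A)] The functors $\Gamma(X;-)$ and $\Gamma(X,*;-)$ lower connectivity by at most $d$.
\item[(B)] A composite of $d+1$ maps of local systems, each zero on homotopy groups, is zero on $H^*(X;-)$.
\end{enumerate}

For a graded local system of complexes $M=(M_n)_{n\geq0}$, put
\[ \varpi_lM=\bigoplus_n H^{n-l}(M_n). \]
Connectivity and truncation of graded objects will refer to the groups $\varpi_l$. Our $G$-spaces have the form $Y=Y_0\times G$, with $G$ acting by right translation on the last factor. The subobjects
\[ \cL(Y)_n=\tau^{\leq n}C^*Y, \]
which carry the cohomology in degrees $\leq n$, form a connective graded $E_\infty$-algebra $\cL(Y)$ in local systems. We have $\varpi_*\cL(Y)=H^*(Y)[t]$, where $H^*(Y)=\varpi_0$ and $t\in\varpi_1$ is the class $1\in H^0(\cL(Y)_1)$.

To speak of the order of vanishing at the identity, we cover $C^*G$ by a free algebra. Consider bifiltered local systems, i.e.\ functors on the poset $\mathbb N\times\mathbb N$, with the Day tensor product. The unit $\mathbf 1$ is the constant functor $\F$. Put
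\[ \cK_{n,u}=\tau^{\leq\min(n,u+1)}C^*G, \]
and let $\cT$ be the free associative algebra on the pointed object $\mathbf 1\to\cK$.

After forgetting the action, $\cK$ is the sum of $\mathbf 1$ and, for each element $\varphi$ of a homogeneous basis of $K^+$, a copy of $\F$ in degree $|\varphi|$ which appears at $(|\varphi|,|\varphi|-1)$. Forgetting the action commutes with tensor products and colimits. So $\cT$ becomes the tensor algebra
\[ B=T(K^+) \]
with zero differential, in which a word $e$ of degree $|e|$ and length $\ell(e)$ appears at $(|e|,|e|-\ell(e))$. We write $\bar e\in K$ for the product of the letters of $e$.

Let a superscript $\circ$ mean that the action is replaced by the trivial one. The equivariant map $\mu^*:C^*G\to (C^*G)^\circ\otimes C^*G$ lifts uniquely to $\cK\to\cK^\circ\otimes\cK$, because
\[ (\cK^\circ\otimes\cK)_{n,u}\to (C^*G)^\circ\otimes C^*G \]
is an equivalence on $\tau^{\leq\min(n,u+1)}$. The same uniqueness for one and for three factors shows that the lift is counital and coassociative up to homotopy. It extends to a map of bifiltered algebras
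\[ \Delta:\cT\to\cT^\circ\otimes\cT \]
with the same two properties.

Now define a graded algebra $\cS$ and $\cS$-modules $\cS=\cS^0\leftarrow\cS^1\leftarrow\cdots$ by
\[ \cS^c_n=\cT_{n,n-c}\qquad(=0\text{ if } n<c). \]
Define $\cR$ and $\cR^c$ from $\cT^\circ\otimes\cT$ in the same way. After forgetting the action, $\cS$ is $B[t]$ and $\cR$ is $(B\otimes B)[t]$, with zero differentials, and $\cS^c$, $\cR^c$ are the $c$-th powers of the ideals generated by the letters and $t$. The universal property of $\cT$ gives maps of algebras
\[ \cS\to\cL(G),\qquad \cR\to\cL(G\times G). \]
Under these, $\Delta:\cS\to\cR$ covers $\mu^*$, and the inclusion $j:\cS\to\cR$ of the second factor covers $pr_2^*$.

The group of \emph{invariant jets} of degree $n$ and order $c$ is
\[ \Jet^n_c=H^n(X;(\cS/\cS^c)_n). \]
The value $s(*)$ of a jet at the base point is an element of degree $n$ in $B$, modulo words of length $\geq c$.

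\begin{prop}\label{extend}
For every $c\geq 2$ there is an $m_0$ with the following property. For all $m\geq m_0$ and $\eta\in K^m$, there is an $s\in\Jet^m_c$ with $s(*)\equiv\eta$ modulo words of length $\geq2$.
\end{prop}

\begin{proof}
Let $\cT_u=\colim_n\cT_{n,u}$, and $\cT_u=0$ for $u<0$. The filtered complex $\Gamma(X;\cT_\bullet)$ has a spectral sequence with
\[ E_1=\bigoplus_uH^*(X;\cT_u/\cT_{u-1}). \]
The corresponding spectral sequence at the base point has all pages equal to $B$. So restriction gives maps $\rho_r:E_r\to B$.

In the coproduct of a class $\varphi\in K^+$, the terms with both factors of positive degree have filtration $|\varphi|-2$, while $\varphi$ has filtration $|\varphi|-1$. Hence on the associated graded object, $\Delta$ induces the coproduct on $B$ for which the letters are primitive. The filtered complex $\cT^\circ_\bullet$ is split, so the spectral sequence of $\Gamma(X;\cT^\circ_\bullet\otimes\cT_\bullet)$ is $B\otimes E_r$. Thus $\Delta$ makes $E_r$ a spectral sequence of $B$-comodules, and $\rho_r$ a map of comodules. All these objects are finite-dimensional in each cohomological degree, so we may pass to the dual modules over $B^\vee$.

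Now $B^\vee$ is a connected graded-commutative Hopf algebra of finite type. By Borel's theorem~\cite[7.11]{mm}, it is a tensor product of monogenic algebras. So it is an increasing union of Noetherian subalgebras over which it is free, and is therefore coherent. That is, its finitely presented graded modules are closed under kernels, cokernels and extensions.

For each $l$, the dual of $\bigoplus_uH^*(X^{(l)},X^{(l-1)};\cT_u/\cT_{u-1})$ is the free $B^\vee$-module on the $l$-cells of $X$. By the long exact sequences of the skeleta, $E_1^\vee$ is finitely presented. Hence so is every $E_r^\vee$. It follows that the kernel of
\[ \rho_c^\vee:B^\vee\to E_c^\vee \]
is a finitely generated ideal. It is a proper ideal, since the unit section shows that $1$ is in the image of $\rho_c$. If $m$ exceeds the degrees of its generators, then all its elements of degree $m$ are decomposable, and so they vanish on the primitive element $\eta\in B$. Therefore $\eta$ is in the image of $\rho_c$.

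This means that some class in $H^m(X;\cT_{m-1}/\cT_{m-1-c})$ restricts to $\eta$ plus longer words. Let $s$ be its image in $H^m(X;\cT_m/\cT_{m-c})$. This group is $\Jet^m_c$, since $H^m(X;-)$ depends only on $\tau^{\leq m}$, and $\tau^{\leq m}(\cT_m/\cT_{m-c})=\cT_{m,m}/\cT_{m,m-c}$.
\end{proof}

We shall need to transport jets to other modules. Call a module $\cQ$ over $\cS$ or $\cR$ \emph{nilpotent} if only finitely many $\varpi_l\cQ$ are non-zero, and each is killed by a power of the augmentation ideal of $B$, respectively $B\otimes B$.

\begin{lemma}\label{rigid}
Let $\cQ$ be a nilpotent $\cS$-module. Every map of modules $\cS\to\cQ$ factors through $\cS/\cS^c$ for $c$ large, and any two factorizations become homotopic after increasing $c$. The same holds for $\cR$.
\end{lemma}

\begin{proof}
It suffices to find a $b$ such that for all $c$, the map of equivariant mapping spectra
\[ \Hom_{\cS}(\cS^c,\cQ)\to\Hom_{\cS}(\cS^{c+b},\cQ) \]
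is zero on homotopy groups. These spectra are the sections of the local systems of non-equivariant mapping spectra. So by (B), we may forget the action.

Then $\cQ$ has a finite filtration whose quotients are restricted along the augmentation $\cS\to\F$. The constants $b$ add under extensions. So it is enough to show that $\F\otimes_\cS\cS^{c+1}\to\F\otimes_\cS\cS^c$ is null. On homology, this is the map
\[ \Tor^{B[t]}_i(\F,\fm^{c+1})\to\Tor^{B[t]}_i(\F,\fm^c), \]
where $\fm$ is the augmentation ideal.

Grade $B[t]$ by length, counting $t$ as a letter. It is a tensor product of free algebras, so $\Tor_i(\F,\F)$ lies in length $i$. By the bar resolution, $\Tor_i(\F,\fm^c)$ lies in lengths $\geq c+i$. By induction on $c$, using $0\to\fm^{c+1}\to\fm^c\to\fm^c/\fm^{c+1}\to0$, it lies in lengths $\leq c+i$. So the source and the target of our map lie in different lengths, and the map is zero. The proof for $\cR$ is the same.
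\end{proof}

\section{The Multiplicative Story}\label{expsec}

We first recall a well-known bound on Steenrod operations in a loop space (see~\cite{rector}; compare~\cite{men}).

\begin{lemma}\label{bound}
Let $\varphi\in K^n$ with $n\geq1$, and let $\theta$ be a Steenrod operation. If $\theta\varphi\neq0$, then $|\theta\varphi|\leq(d-1)n$. In particular, $\varphi^{p^i}=0$ whenever $p^i\geq d$.
\end{lemma}

\begin{proof}
The spectrum $\Sigma^\infty\Omega X$ is the limit of a tower whose $i$-th layer is $\Sigma^{-i}\Sigma^\infty X^{\wedge i}$ (see~\cite{rector,arone}). This layer is $i$-connective, so $\varphi$ comes from the $n$-th stage. The cohomology of that stage vanishes above degree $(d-1)n$.
\end{proof}

By Borel's theorem and Lemma~\ref{bound}, $K$ is a tensor product of truncated polynomial algebras on even classes and exterior algebras on odd classes. We fix such a set of \emph{Borel generators}. Let $q\geq p$ be the least power of $p$ such that all but finitely many of them satisfy $\xi^q=0$, and put
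\[ \nu=q/p . \]

A \emph{weighted algebra} is a non-unital $E_\infty$-algebra $\cB=(\cB(N))_{N\geq1}$ in $\F$-complexes graded by the positive integers. Weighted algebras form a symmetric monoidal category under the Segre product
\[ (\cB\#\cB')(N)=\cB(N)\otimes\cB'(N); \]
this is the pointwise tensor product of algebras over an operad~\cite[3.2.4]{ha}. A graded or weighted algebra $L$ has Veronese algebras $L^{[n]}$, whose weight $N$ part is the $Nn$-th component of $L$. Since $Nn$ is additive in each variable, the $\cL(Y)^{[n]}$, $n\geq 0$, form a graded commutative algebra with respect to $\#$.

For $n\geq1$, take the free weighted algebra on a class $\varphi$ of weight $1$ and cohomological degree $n$, and attach a cell killing $\varphi^q$. Let $\cA_n$ be the free $G$-object on the result, in the category of weighted algebras. Then
\begin{equation}\label{letter}
\begin{gathered}
\cA_n(1)=\Sigma^{-n}C_*G,\qquad H^{>Nn}(\cA_n(N))=0,\\
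H^{Nn}(\cA_n(N))\text{ is spanned by }\varphi^N\text{, and is zero for }N\geq q.
\end{gathered}
\end{equation}
Indeed, the weight $1$ part commutes with colimits. Colimits also preserve the vanishing condition, and on algebras which satisfy it, the ordinary algebra $\bigoplus_NH^{Nn}$ is a left adjoint functor. As $G$ is connected, forming the free $G$-object does not change that algebra.

A \emph{letter} of degree $n$ on $Y$ is an equivariant map $\cA_n\to\cL(Y)^{[n]}$. It has an underlying class $\varphi\in H^n(Y)$ with $\varphi^q=0$, and every such class underlies a letter. An \emph{alphabet} is a family of letters, finitely many of each degree. Write $n_i$ and $\varphi_i$ for the degree and the class of the $i$-th letter, and $V_i$ for $\cA_{n_i}(1)$ placed in grading $n_i$. For a finite set $A$ of indices, put $V_A=\bigotimes_{i\in A}V_i$ and $n_A=\sum_{i\in A}n_i$.

The tensor product over $\cL(Y)$ of the maps $V_i\otimes\cL(Y)\to\cL(Y)$ is a diagram $A\mapsto V_A\otimes\cL(Y)$, indexed by the finite sets under reverse inclusion. Put
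\[ \cJ(Y)=\colim_{|A|>d}V_A\otimes\cL(Y). \]
Let $\cQ(Y)$ be the $\cL(Y)$-module obtained from the cofiber of $\cJ(Y)\to\cL(Y)$ by killing $\varpi_l$ for $l>d$. These constructions are functorial for equivariant maps $Y'\to Y$ such that the alphabet of $Y'$ contains the pullback of the alphabet of $Y$.

We use the following alphabets.
\begin{itemize}
\item On $G$, take $2d+1$ letters for each Borel generator with $\xi^q=0$.
\item On $G\times G$, take the pullbacks of these letters along $\mu$ and along $pr_2$, together with one letter for each class $pr_1^*\varphi_i$.
\item Let $Z_0=*$ and $Z_i=K(\F,i)$ for $i\geq1$. On $Z_i\times G^a$, $a=1,2$, take the pullback of the alphabet of $G^a$.
\end{itemize}

\begin{lemma}\label{nilp}
The $\cS$-module $\cQ(G)$ and the $\cR$-module $\cQ(G\times G)$ are nilpotent.
\end{lemma}

\begin{proof}
Let $Y$ be $G$ or $G\times G$, and write $\cL=\cL(Y)$ and $\Lambda=\varpi_0\cL$. The ideal $I\subset\Lambda$ generated by the $\varphi_i$ has finite codimension, so it contains a power of the augmentation ideal. Let $M$ be the cofiber of $\cJ(Y)\to\cL$. It is connective, and we must show that a power of $I$ kills $\varpi_lM$ for $l\leq d$. Since $\Lambda$ is the cofiber of $t$ on $\cL$, there are exact sequences
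\[ \varpi_{l-1}M\to\varpi_lM\to\varpi_l(M\otimes_\cL\Lambda). \]
So it suffices to treat $M\otimes_\cL\Lambda$.

The cubical filtration of this module has $d+1$ quotients, namely
\[ \bigoplus_{|A|=a}V_A\otimes\bigotimes_{i\notin A}\mathrm{cofib}(V_i\otimes\Lambda\to\Lambda),\qquad 0\leq a\leq d, \]
where the big tensor product is over $\Lambda$. Forget the action. Then the $i$-th cofiber is the sum of the ordinary Koszul complex on $\varphi_i$ and a $2$-connective free $\Lambda$-module. Expand the tensor product accordingly. A summand which contributes to $\varpi_{\leq d}$ has a Koszul factor for all indices $i$, with at most $d+d/2$ exceptions. Each class $\varphi_i$ occurs at least $2d+1$ times in the alphabet. So the homology of such a summand is killed by $I$.
\end{proof}

Fix an even $m>0$. Let $P_i$ be the quotient of $H^*(Z_i)$ by the ideal generated by the odd classes. By the calculations of Cartan and Serre, $P_i$ is a polynomial ring. For $Y=Z_i\times G^a=Y_0\times G$, put
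\[ \widehat H(Y)=P_i\otimes K(m)^{\otimes a}, \]
a quotient of $H^*(Y)$. Let $U(Y)$ be the multiplicative group of those series $1+\sum_{N\geq1}g_Nw^N$, with $g_N\in\widehat H(Y)$ of degree $N\nu m$, which restrict to $1$ on $Y_0\times\{1\}$. Any series of this shape can be \emph{normalized} to an element of $U(Y)$, by dividing it by its restriction.

\begin{prop}\label{exp}
There are homomorphisms
\[ \Exp:H^m(X;\cQ(Y)_m)\to U(Y) \]
with the following properties.
\begin{enumerate}
\item If $Y=G$ and $s(*)$ is the image of $\xi\in K^m$, then $\Exp(s)=1\pm\xi^\nu w+\cdots$.
\item Let $f:Y'\to Y$ be an equivariant map which induces a map on $\widehat H$, and suppose that the alphabet of $Y'$ contains the pullback of that of $Y$. Then $\Exp(f^*s)$ is the normalization of $f^*\Exp(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cB$ be a weighted algebra whose components are connective. Then $\F\oplus\prod_N\cB(N)$ is an augmented $E_\infty$-ring. Let $\fg(\cB)$ be the fiber of the map induced by the augmentation on the spectra of units~\cite{may}. Thus
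\[ \pi_0\fg(\cB)=1+\prod_N\pi_0\cB(N),\qquad \pi_l\fg(\cB)=\prod_N\pi_l\cB(N)\quad(l>0). \]
Killing the weights $\geq2$ leaves a trivial square-zero extension, which gives a natural map of spectra $\fg(\cB)\to\cB(1)$. We use the following lemma, proved below.

\begin{lemma}\label{units}
On weighted algebras with connective components, there are:
\begin{enumerate}
\item a natural map of spectra $\mathrm{Fr}:\cB(1)\to\cB(\nu)$ which is $x\mapsto x^\nu$ on $\pi_0$;
\item a functor $\fh$ to spectra and a natural map $\fh\to\fg$, such that the fiber of the composite $\fh(\cB)\to\cB(1)$ is $l$-connective whenever $\cB(N)$ is $l$-connective for all $N\geq p$.
\end{enumerate}
\end{lemma}

Let $W$ be the augmentation ideal of the polynomial algebra on a generator of weight $1$ and homological degree $m$. It is strictly commutative because $m$ is even. For $n_A\leq m$, form the local system of weighted algebras
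\[ \cB_A=W\ \#\ \cL(Y)^{[m-n_A]}\ \#\ \mathop{\#}_{i\in A}\cA_{n_i}. \]
This is a functor of $A$, obtained from the maps $\cA_{n_i}\to\cL(Y)^{[n_i]}$ and the graded commutative algebra $\cL(Y)^{[\bullet]}$ in the same way as $A\mapsto V_A\otimes\cL(Y)$. (To form the relative tensor product, embed weighted algebras into presheaves with the Day product. The terms with $n_A\leq m$ are representable.) The weight $1$ part is a symmetric monoidal functor, and $(V_A\otimes\cL(Y))_m=0$ for $n_A>m$. So
\[ \colim_{|A|>d}\cB_A(1)=\Sigma^m\cJ(Y)_m. \]

By~(\ref{letter}), all $\cB_A(N)$ are connective, and
\begin{equation}\label{key}
\cB_A(N)\text{ is $|A|$-connective for }N\geq q.
\end{equation}
Put $\cB'_A=\cB_A^{[\nu]}$. Lemma~\ref{units} gives maps of local systems of spectra
\begin{equation}\label{zigzag}
\Sigma^m\cJ(Y)_m\xrightarrow{\ \mathrm{Fr}\ }\colim_{|A|>d}\cB'_A(1)\longleftarrow\colim_{|A|>d}\fh(\cB'_A)\longrightarrow\fg(\cB'_\emptyset).
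\end{equation}
By~(\ref{key}), the fiber of the middle map is $(d+1)$-connective. By (A), that map is an isomorphism on $\pi_{-1}\Gamma(X,*;-)$.

Next we identify the target. Let $\fu=\fg(W^{[\nu]})$. The group $\fu^0(Y)$ consists of the series $1+\sum g_Nw^N$ with $g_N\in H^{N\nu m}(Y)$, and $\fg(\cB'_\emptyset)$ is the connective cover of the function spectrum $F(Y_+,\fu)$. We have $\Gamma(X;F(Y_+,\fu))=F(Y_{0+},\fu)$, and this is a summand of $F(Y_+,\fu)$. Since $X$ is connected, passing to the connective cover does not change $\pi_{-1}\Gamma(X,*;-)$. So the connecting map gives an isomorphism
\[ \delta:\fu^0(Y)/\fu^0(Y_0)\cong\pi_{-1}\Gamma(X,*;\fg(\cB'_\emptyset)). \]
After normalizing and reducing the coefficients to $\widehat H(Y)$, we obtain from~(\ref{zigzag}) a homomorphism
\begin{equation}\label{relexp}
\pi_{-1}\Gamma(X,*;\Sigma^m\cJ(Y)_m)\to U(Y).
\end{equation}

We claim that~(\ref{relexp}) vanishes on $\delta\pi_0(\Sigma^m\cJ(Y)_m)$. This subgroup is generated by the elements $\delta y$ with $y\in\pi_0\cB_A(1)$ and $|A|>d$. Lift $\mathrm{Fr}(y)$ to $\pi_0\fh(\cB'_A)$. By the naturality of $\delta$, the image of $\delta y$ is the normalization of a series coming from $\pi_0\fg(\cB_A')$. By~(\ref{letter}), all its coefficients $g_N$ are multiples of $\varphi_i$, for any $i\in A$. Since $|A|\geq2$ and $n_A\leq m$, we have $n_i<m$. As $\varphi_i$ comes from $G^a$, it vanishes in $\widehat H(Y)$. This proves the claim.

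Since $\Sigma^m\cJ(Y)_m$ is connective, the quotient of the source of~(\ref{relexp}) by this subgroup is $H^{m+1}(X;\cJ(Y)_m)$. By (A), the truncation in the definition of $\cQ(Y)$ does not affect $H^m(X;\cQ(Y)_m)$. So we may define $\Exp$ as the composite
\[ H^m(X;\cQ(Y)_m)\xrightarrow{\ \partial\ }H^{m+1}(X;\cJ(Y)_m)\to U(Y). \]

Every step is natural, which gives (2). For (1), a homotopy between $s(*)$ and the image of $\xi$ determines a relative lift of $\partial s$ whose image in $\pi_{-1}\Gamma(X,*;\Sigma^m\cL(G)_m)$ is $\pm\delta\xi$. The two middle terms of~(\ref{zigzag}) map to $\cB'_\emptyset(1)$, compatibly with $\mathrm{Fr}$ on $\cB_\emptyset$ and with the projection $\fg(\cB'_\emptyset)\to\cB'_\emptyset(1)$. So the coefficient $g_1$ satisfies $\delta g_1=\pm\delta(\xi^\nu)$. Here $\delta$ is injective, because $\pi_0\Gamma(X;\cB'_\emptyset(1))=H^{\nu m}(*)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{units}]
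For (1), let $M$ be an $\F$-complex. The Tate diagonal~\cite[III.1]{ns}, followed by the map from the smash product to the tensor product over $\F$, is a natural map of spectra $M\to(M^{\otimes p})^{tC_p}$. For $M=\F$ it sends $1$ to $1$. Multiply by the class in $\pi_1\F^{tC_p}$ whose boundary is the canonical generator of $\pi_0\F_{hC_p}$, and apply the boundary map of the Tate sequence. We obtain a natural map $M\to(M^{\otimes p})_{hC_p}$. By naturality for the maps $\F\to M$, it is $x\mapsto x^{\otimes p}$ on $\pi_0$. Composing with the multiplication gives $\cB(N)\to\cB(pN)$, and we iterate. If $\nu=1$, then $\mathrm{Fr}$ is the identity.

For (2), let $\cB_{<p}$ be the quotient of $\cB$ by the weights $\geq p$, and let $\fk$ be the fiber of $\fg(\cB_{<p})\to\cB(1)$. Choose an integer $\omega$ which generates $\F^\times$. Multiplication by $\omega^N$ in weight $N$ is a symmetric monoidal automorphism of the identity functor on graded complexes. So it induces a natural automorphism $\sigma$ of the fiber sequence
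\[ \fk\to\fg(\cB_{<p})\to\cB(1). \]
The endomorphism $\sigma-\omega$ is zero on $\pi_*\cB(1)$. It is invertible on $\pi_*\fk$, since these groups are filtered with quotients $\pi_*\cB(N)$, $1<N<p$, and $\omega^N\neq\omega$ in $\F$ for such $N$. Hence $\fk$ maps by an equivalence to the telescope of $\sigma-\omega$ on $\fg(\cB_{<p})$. This gives a natural splitting $\fg(\cB_{<p})\simeq\cB(1)\times\fk$.

Let $\fh(\cB)$ be the fiber of $\fg(\cB)\to\fk$. The fiber of $\fh(\cB)\to\cB(1)$ is then the fiber of $\fg(\cB)\to\fg(\cB_{<p})$, whose $l$-th homotopy group is in bijection with $\prod_{N\geq p}\pi_l\cB(N)$.
\end{proof}

\section{A Character for Loop Space Homology}\label{charsec}

Both main theorems follow from the next result.

\begin{theor}\label{char}
There is an $m_0$ with the following property. Let $m\geq m_0$ be even, let $\E\supseteq\F$ be a field, and let $H'\subseteq H(m)\otimes\E$ be a graded Hopf subalgebra. Suppose that $\eta^\nu$ is non-zero on $H'$ for some $\eta\in K^m$. Then there is a homomorphism of $\E$-algebras from $H'$ to a commutative domain which does not vanish on the elements of positive degree.
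\end{theor}

By Lemmas~\ref{rigid} and~\ref{nilp}, the map $\cS\to\cL(G)\to\cQ(G)$ factors through a map of modules
\[ \lambda:\cS/\cS^c\to\cQ(G) \]
for some $c$. We fix $\lambda$, and use it for all larger $c$ as well. We need to know how it behaves under left translation.

\begin{lemma}\label{coact}
There are integers $a\geq1$ and $c_*\geq 2$ with the following property. For all $n$, all $c\geq c_*$ and all $s\in\Jet^n_{c+a}$, there are jets $s_e\in\Jet_c^{n-|e|}$, indexed by the basis words $e$ of $B$ with $\ell(e)<a$ and $|e|\leq n$, such that $s_1$ is the image of $s$ and
\[ \mu^*\lambda(s)=\sum_e pr_1^*\bar e\cdot pr_2^*\lambda(s_e)\quad\text{in } H^n(X;\cQ(G\times G)_n). \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{char}, given Lemma~\ref{coact}]
Put $c_r=c_*+(d+1-r)a$ for $0\leq r\leq d+1$, and take $m_0$ from Proposition~\ref{extend} for $c=c_0$. Let $K'$ be the dual of $H'$, a quotient Hopf algebra of $K(m)\otimes\E$. Let $\iota_i\in H^i(Z_i)$ be the fundamental class, with $\iota_0=1$. For a jet $s$ of degree $m-i$ and order at least $c_*$, the product $\iota_i\cdot\lambda(s)$ lies in $H^m(X;\cQ(Z_i\times G)_m)$. Let
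\[ g(s)\in(P_i\otimes K')[[w]] \]
be the image of $\Exp(\iota_i\cdot\lambda(s))$.

Call a triple $(r,i,s)$ \emph{active} if
\[ 0\leq r\leq d,\qquad rm/d\leq i\leq m,\qquad s\in\Jet^{m-i}_{c_r},\qquad g(s)\neq1. \]
Active triples exist. Indeed, take the jet $s$ which Proposition~\ref{extend} provides for $\eta$. The value of $\lambda(s)$ at the base point is the image of $\eta$ plus decomposables, and decomposables of degree $m$ vanish in $K(m)$. By Proposition~\ref{exp}(1), $g(s)=1\pm\eta^\nu w+\cdots\neq1$. So $(0,0,s)$ is active.

Choose an active triple $(r,i,s)$ with $r$ maximal, and write $g=g(s)$. We will show that $g$ is grouplike. Apply Lemma~\ref{coact} with $c=c_{r+1}$, pull the formula back to $Z_i\times G\times G$, multiply it by $\iota_i$, and apply $\Exp$. By Proposition~\ref{exp}(2), we obtain
\begin{equation}\label{cop}
\mu^*g=(g\otimes1)\,(1\otimes g)\prod_{e\neq1}(f_e\otimes 1)\,g(s_e)\quad\text{in }(P_i\otimes K'\otimes_\E K')[[w]].
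\end{equation}
The first factor comes from normalization and the second from the empty word. The homomorphism $f_e:P_{i+|e|}\to P_i\otimes K'$ is induced by the map $Z_i\times G\to Z_{i+|e|}$ classifying $\iota_i\otimes\bar e$.

Each factor with $e\neq1$ equals $1$. Suppose first that $|e|\geq m/d$. Then
\[ (r+1)m/d\leq i+|e|\leq m. \]
The triple $(r+1,i+|e|,s_e)$ is not active, by the maximality of $r$, so $g(s_e)=1$. Suppose next that $0<|e|<m/d$. By Lemma~\ref{bound}, every non-zero class $\theta\bar e$ has positive degree less than $m$, and so vanishes in $K'$. By the Cartan formula, $f_e$ kills all the generators $\theta\iota_{i+|e|}$. Hence $(f_e\otimes1)g(s_e)$ is the image of the restriction of $g(s_e)$ to the base point of $Z_{i+|e|}$. By Proposition~\ref{exp}(2), this restriction is $\Exp(0)=1$, because $\iota_{i+|e|}$ restricts to zero.

So~(\ref{cop}) says that $g$ is grouplike. Therefore
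\[ \chi:H'\to(P_i\otimes\E)[[w]],\qquad \chi(h)=\langle g,h\rangle, \]
is a homomorphism of algebras. It is unital because $g$ is normalized. It does not vanish in positive degrees because $g\neq1$. Its target is a commutative domain.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{coact}]
By Lemmas~\ref{rigid} and~\ref{nilp}, the map $\cR\to\cQ(G\times G)$ factors through a map of $\cR$-modules $\lambda':\cR/\cR^a\to\cQ(G\times G)$ for some $a\geq1$.

The module $\cQ(G\times G)$ is also nilpotent over $\cS$, acting either through $\Delta$ or through $j$. For the first action, $\lambda'\Delta$ and $\mu^*\lambda$ are two factorizations of the same map out of $\cS$. For the second, so are $\lambda'j$ and $pr_2^*\lambda$. By Lemma~\ref{rigid}, there is a $c_*\geq\max(a,2)$ such that
\[ \lambda'\Delta\simeq\mu^*\lambda,\qquad\lambda'j\simeq pr_2^*\lambda\qquad\text{on }\cS/\cS^c\text{ for } c\geq c_*. \]

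The splitting of $\cT^\circ$ into words gives a decomposition of local systems
\[ (\cR/\cR^{c+a})_n=\bigoplus_{\ell(e)<c+a}e\cdot j\,(\cS/\cS^{c+a-\ell(e)})_{n-|e|}. \]
Write $\Delta s=\sum e\cdot j(s_e)$ accordingly. Then $s_1=s$, since $\Delta$ is counital. The terms with $\ell(e)\geq a$ vanish in $\cR/\cR^a$. For the other terms, $s_e$ has order greater than $c$, and we reduce it to order $c$. Applying the $\cR$-linear map $\lambda'$ gives the formula.
\end{proof}

To apply Theorem~\ref{char}, we need even generators of large degree. We use the theorem of F\'elix, Halperin, Lemaire and Thomas~\cite[Theorem A]{fhlt} that for a simply connected finite complex, $\Ext^i_H(\F,H)\neq0$ for some $i$.

\begin{lemma}\label{many}
If $\widetilde H_*(X)\neq0$, then $K$ has infinitely many even Borel generators.
\end{lemma}

\begin{proof}
If $K$ were finite-dimensional, the top corner of the Serre spectral sequence of the path fibration would survive. So there are infinitely many generators.

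Suppose that all the generators of degree $\geq m$ are odd. The classes of degree $<m$ generate a Hopf subalgebra of $K$. The quotient by it is dual to a normal Hopf subalgebra $N\subseteq H$. The $p$-th powers of positive degree vanish in this quotient, so $N$ is primitively generated~\cite[Section 4]{mm}. Its primitives are all odd, so their brackets and squares vanish. Thus $N$ is an exterior algebra on infinitely many generators.

Since $H$ is free over $N$, and $N$ has no socle, $\Hom_N(\F,H)=0$. The dual module $K$ is free over every finitely generated exterior subalgebra of $N$. Passing to the union gives $\Tor^N_i(K,\F)=0$ for $i>0$, and by duality $\Ext^i_N(\F,H)=0$ for $i>0$. The spectral sequence of the extension $N\to H\to H/\!/N$ now gives $\Ext^*_H(\F,H)=0$, which contradicts~\cite{fhlt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Infinitely many even Borel generators satisfy $\eta^\nu\neq0$. For $q=p$ this is Lemma~\ref{many}, and for $q>p$ it follows from the minimality of $q$. Choose one of degree $m\geq m_0$. The algebra $K(m)$ is the tensor product of the Borel factors with even generators of degree $\geq m$, so $\eta^\nu\neq0$ in $K(m)$. Theorem~\ref{char} gives a homomorphism $\chi$ from $H(m)$ to a domain which does not vanish in positive degrees. This already shows that $H$ is not nil.

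It remains to find a primitive element. Let $K_i$ be the quotient of $K(m)$ by the ideal generated by the $p^i$-th powers of positive degree, and let $H_i$ be its dual. Then $\F=H_0\subseteq H_1\subseteq\cdots$, and $H_i=H(m)$ for large $i$ by Lemma~\ref{bound}. Let $i\geq1$ be least such that $\chi$ does not vanish on $H_i^+$.

Let $L\subseteq K_i$ be the Hopf subalgebra of $p^{i-1}$-th powers. Then $K_i/\!/L=K_{i-1}$, so $L^\vee=H_i/\!/H_{i-1}$, and the restriction of $\chi$ to $H_i$ factors through $L^\vee$. The $p$-th powers of positive degree in $L$ vanish, so $L^\vee$ is primitively generated. Hence $\chi(y)\neq0$ for some homogeneous primitive $y\in L^\vee$, and $y$ has infinite height.

The $p^{i-1}$-th power map $K_i\to L$ is a surjection of Hopf algebras which multiplies degrees by $p^{i-1}$. Its dual embeds $L^\vee$ in $H_i\subseteq H$. The image of $y$ is the required element $x$.
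\end{proof}

Finally, we prove Theorem~\ref{domain}. The argument follows Higman's proof~\cite{higman} that the group ring of a locally indicable group is a domain.

\begin{proof}[Proof of Theorem~\ref{domain}]
The hypothesis implies $q=p$, so $\nu=1$. Let $m_0$ be as in Theorem~\ref{char}. We show that $yz\neq0$ for all fields $\E\supseteq\F$ and all non-zero homogeneous $y,z\in H(m_0)\otimes\E$, by induction on $|y|+|z|$. The case $|y|+|z|=0$ is clear.

Suppose that $yz=0$. Let $H'$ be the smallest graded Hopf subalgebra containing $y$ and $z$, and let $m\geq m_0$ be its lowest positive degree. Then $m$ is even, $H'\subseteq H(m)\otimes\E$, and some $\eta\in K^m$ is non-zero on $H'$. Theorem~\ref{char} gives a homomorphism $\chi$ from $H'$ to a field $\E'\supseteq\E$ which does not vanish in positive degrees. Writing $\sum h'\otimes h''$ for the coproduct of $h$, define a homomorphism of algebras
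\[ \rho:H'\to(H'\otimes_\E\E')[v],\qquad\rho(h)=\sum h'\,\chi(h'')\,v^{|h''|}. \]
The constant term of $\rho(h)$ is $h$.

The leading coefficients of $\rho(y)$ and $\rho(z)$ are non-zero homogeneous elements with zero product. If either polynomial were non-constant, the sum of their degrees would be less than $|y|+|z|$, contrary to the induction hypothesis. So $\rho(y)=y$ and $\rho(z)=z$.

The elements with $\rho(h)=h$ form a graded subalgebra of $H'$. They also form a subcoalgebra, since by coassociativity and cocommutativity, the coproduct intertwines $\rho$ with both $1\otimes\rho$ and $\rho\otimes1$. So they form all of $H'$. Applying the counit shows that $\chi$ vanishes in positive degrees, a contradiction.

Thus $H(m_0)$ has no zero divisors, and neither do its subalgebras $H(m)$ for $m\geq m_0$. An even primitive of degree $\geq m_0$ vanishes on the ideal defining $K(m_0)$, so it lies in $H(m_0)$. For $p=2$, that ideal is generated by the positive part of the Hopf subalgebra generated by $K^{<m_0}$, which is finite-dimensional by Lemma~\ref{bound}. So $H(m_0)$ is normal in $H$, and $H$ is free of finite rank over it.
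\end{proof}

\end{document}
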